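\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{warning}[thm]{Warning}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\op}{\operatorname}
\newcommand{\bdry}{\partial}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{S}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\At}{\mathsf{A}}
\newcommand{\s}{\vskip.1in\noindent}

\begin{document}

\title[Dga homotopies in contact homology]{Families of virtual chains and dga homotopies in contact homology}
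\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to dga homotopy, the morphism of contact homology dgas induced by a Liouville cobordism is independent of all choices and compatible with composition. Hence contact homology, as constructed by Pardon, lifts to a functor to the homotopy category of commutative dgas over $\Q$, and the linearized contact homology of a Liouville filling is an invariant of the filling. We also show that the dgas for any two choices of auxiliary data are isomorphic after stabilization. The main tool is a version of the virtual chain complex built from families of singular simplices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Contact homology is the part of the symplectic field theory (SFT) of Eliashberg-Givental-Hofer \cite{EGH} which counts rational holomorphic curves with one positive puncture. It assigns a commutative differential graded algebra (dga) to a closed contact manifold and a dga morphism to a Liouville cobordism. Starting from the compactness theorem of \cite{BEHWZ}, the theory was constructed by Bao-Honda \cite{BH} using semi-global Kuranishi charts and by Pardon \cite{Pa2} using the implicit atlases of \cite{Pa1}. Both papers prove that the homology of the dga is an invariant and that cobordisms induce maps on homology. However, their homotopies are only linear maps, whereas \cite{EGH} calls for homotopies through dga morphisms; this is the first item of the warning in the introduction of \cite{BH}. Chaidez \cite{Cha} later showed by an algebraic argument that the set of all linearized contact homologies is an invariant, and pointed out that this does not single out the one which belongs to a given filling. The need for dga homotopies is recorded again in the recent paper \cite{Zh}.

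The purpose of this paper is to construct these homotopies for Pardon's dga. By {\em auxiliary data} for a closed cooriented contact manifold $(M,\xi)$ we mean a triple $\D=(\alpha,J,\theta)$ as in \cite{Pa2}: a nondegenerate contact form, a compatible complex structure on $\xi$, and a perturbation datum. Let $\A(\D)$ be the resulting $\Z/2$-graded dga over $\Q$. Writing $\Omega=\Q[r,dr]$, a {\em dga homotopy} from $f_0$ to $f_1:\A\to\B$ is a dga morphism $\A\to\B\otimes\Omega$ which restricts to $f_i$ at $r=i$. We then write $f_0\simeq f_1$. Finally, let $\St$ be the free commutative dga on countably infinitely many pairs $(u,du)$ with $u$ even and countably infinitely many with $u$ odd. Our first result is:

\begin{thm}\label{thm: invariance}
Let $\D_1$ and $\D_2$ be auxiliary data for $(M,\xi)$.
\begin{enumerate}
\item The morphisms $\A(\D_1)\to\A(\D_2)$ induced by the trivial cobordism lie in a single dga homotopy class. These classes are homotopy equivalences and are closed under composition.
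\item The dgas $\A(\D_1)\otimes\St$ and $\A(\D_2)\otimes\St$ are isomorphic.
\end{enumerate}
\end{thm}

It is deduced from the following theorem, which is our main result.

\begin{thm}\label{thm: cobordisms}
Let $W$ be a Liouville cobordism from $(M_+,\xi_+)$ to $(M_-,\xi_-)$, let $\D_\pm$ be auxiliary data for its ends, and let $\Phi_W:\A(\D_+)\to\A(\D_-)$ be defined using any almost complex structure and perturbation datum which extend $\D_\pm$.
\begin{enumerate}
\item The dga homotopy class of $\Phi_W$ depends only on $\D_\pm$ and the deformation class of $W$.
\item If $W$ is obtained by gluing $W_1$ on top of $W_2$, then $\Phi_W\simeq\Phi_{W_2}\circ\Phi_{W_1}$ for any auxiliary data on the middle manifold.
\item If $W$ is trivial and $\D_+=\D_-$, then $\Phi_W\simeq\op{id}$.
\end{enumerate}
Hence the contact homology functor lifts to the homotopy category of commutative dgas over $\Q$.
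\end{thm}

\begin{cor}\label{cor: fillings}
Let $W$ be a Liouville filling of $(M,\xi)$. The dga homotopy class of the augmentation $\Phi_W:\A(\D)\to\Q$ is an invariant of the deformation class of $W$ and is preserved by the equivalences of Theorem~\ref{thm: invariance}(1). The isomorphism class of the linearized contact homology of $W$ is independent of all choices.
\end{cor}

The difficulty is that, in a $1$-parameter family, a curve of index $-1$ may occur several times in one building. The boundary strata are fiber products over the parameter interval, and a product perturbation of a fiber product is in general not transverse. We avoid counting such buildings. Instead we prove that, below each action level, the homotopy class of $\Phi_W$ is a {\em locally constant function of the parameter}. For a fixed parameter, the virtual fundamental chains are unique up to a multiplicative homotopy. They involve finitely many singular simplices, and these can be moved into the nearby fibers, compatibly with all fiber products, because the thickened moduli spaces are topological submersions over the parameter interval. A Mittag-Leffler argument then removes the action bound.

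\begin{rmk}
The closest earlier work on homotopies is the preprint of Ishikawa \cite{Is}. It constructs SFT in a different framework, and treats the above difficulty using smooth Kuranishi structures and continuous families of multisections, in order to obtain the homotopies of \cite{EGH}. We know of no comparison of that theory with \cite{Pa2} or \cite{BH}. Our argument applies to the rational counts of \cite{Pa2} and needs only topological gluing. For the Legendrian analog see Ekholm-Honda-K\'alm\'an \cite{EHK}.

The moduli spaces, atlases, and virtual chain complexes below are Pardon's, and the lifting arguments are standard obstruction theory in the style of Sullivan \cite{Su}. Theorem~\ref{thm: invariance}(2) is modeled on Chekanov's stable invariance \cite{Che} and does not seem to appear in the literature for closed contact manifolds. Its proof is an algebraic form of Mather's telescope trick \cite{Ma} and uses only that the two dgas are homotopy equivalent.
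\end{rmk}

\begin{warning}
We do {\em not} compare the dga of \cite{Pa2} with that of \cite{BH}. We also do {\em not} show that our homotopies are unique up to higher homotopy. In particular, the isomorphisms of linearized contact homology in Corollary~\ref{cor: fillings} are not claimed to be canonical.
\end{warning}

\s
{\em Outline of the paper.} Section~\ref{section: dgas} contains some algebraic preliminaries. In Section~\ref{section: moduli} we state the results of \cite{Pa1,Pa2} that we use, and in Section~\ref{section: counts} we explain how to pass from virtual chains to homotopy classes of curve counts. Local constancy is proved in Section~\ref{section: constancy}. The theorems and the corollary are deduced in Section~\ref{section: contact homology}.

\section{Triangular dgas}\label{section: dgas}

All dgas are unital, graded commutative, and defined over $\Q$, and we use Koszul signs. Let $\Omega_n$ be the dga of polynomial forms on the $n$-simplex, so that $\Omega_1=\Omega$. When a homological $\Z$-grading is present, $dr$ has degree $-1$.

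\begin{defn}
An extension $\B\subset\B\otimes\op{Sym}(U)$ of dgas is {\em triangular} if $U$ has a well-ordered homogeneous basis such that the differential of each basis element lies in the subalgebra generated by $\B$ and the earlier basis elements. A dga is {\em triangular} if it is a triangular extension of $\Q$.
\end{defn}

Ordering the Reeb orbits by action shows that $\A(\D)$ is triangular. A morphism out of a triangular dga $\A$ lifts through any surjective quasi-isomorphism, one generator at a time. Applying this to the restriction of forms from a simplex to a horn, we see that $\op{Hom}(\A,\B\otimes\Omega_\bullet)$ is a Kan complex. Hence $\simeq$ is an equivalence relation. It is clearly preserved by composition.

\begin{lemma}[Parallel transport]\label{lemma: transport}
Let $\mathfrak C$ be a triangular extension of $\B\otimes\Omega$, with restrictions $\mathfrak C_0$ and $\mathfrak C_1$ to $r=0,1$. There is an isomorphism $\mathfrak C\to\mathfrak C_0\otimes\Omega$ which is the identity on $\B\otimes\Omega$ and at $r=0$. In particular, $\mathfrak C_0$ and $\mathfrak C_1$ are isomorphic extensions of $\B$.
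\end{lemma}

\begin{proof}
Write the differential as $d_r+dr\,(\bdry_r+k_r)$, where $k_r$ is an even $\B$-linear derivation of $\B\otimes\op{Sym}(U)$. That its square is zero gives $\bdry_rd_r+[k_r,d_r]=0$. Define $\B$-algebra maps $h_r$ inductively on the basis by
$$h_r(u)=u+\int_0^r h_\rho(k_\rho u)\,d\rho.$$
This makes sense, and is polynomial in $r$, since $k_\rho u$ only involves earlier generators. Each $h_r$ is unitriangular, hence invertible, and $\bdry_rh_r=h_rk_r$. Therefore $h_rd_rh_r^{-1}$ is independent of $r$, and $h_r$ conjugates $\bdry_r+k_r$ to $\bdry_r$.
\end{proof}

\section{Moduli spaces and virtual chains}\label{section: moduli}

In this section we recall the constructions of \cite{Pa1,Pa2} in the form that we need. The only addition is Lemma~\ref{lemma: product}, which is a change of coordinates in Pardon's gluing theorem. We grade virtual chains by dimension.

\subsection{Families}

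We consider families $\{(\widehat W_b,J_b)\}_{b\in B}$ of completed Liouville cobordisms from $M_+$ to $M_-$, where $J_b$ is tame and agrees at the ends with the fixed data $\D_\pm$. There are two cases:
\begin{enumerate}
\item[(Def)] $B=[0,1]$ and the family is constant near infinity. This is Setup III of \cite{Pa2}.
\item[(Comp)] $B=[0,\infty]$, and for large $b$ the cobordism $\widehat W_b$ is obtained by gluing $W_1$ on top of $W_2$ with a neck of length $b$. We fix auxiliary data $\D_0$ on the middle manifold $M_0$. This is Setup IV of \cite{Pa2}.
\end{enumerate}
A symplectization is Setup I and a single cobordism is Setup II. A subscript $b$ on a space over $B$ denotes its fiber.

\subsection{Trees}

Let $\T^\pm$ and $\T$ be the categories of trees of \cite[Section 2.1]{Pa2} for the two ends and for the cobordism. An object $T\in\T$ is a connected tree with one positive end, whose edges are labeled by Reeb orbits. Each vertex is labeled by a homotopy class and lies in the upper symplectization, the cobordism, or the lower symplectization. A morphism $T'\to T$ describes a gluing. We call it a {\em face} of $T$, and a {\em proper} face if it is not an isomorphism. Trees can be {\em concatenated} along matching ends. A tree is {\em maximal} if it consists of one vertex in the cobordism. We write $d(T)$ for the virtual dimension at a fixed parameter and $\mathfrak o_T$ for the orientation line.

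Let $\M(T)\to B$ be the compact moduli space of pairs consisting of $b\in B$ and a building in $\widehat W_b$ whose type is a face of $T$. A point is {\em interior} if its type is $T$; the other points form $\bdry\M(T)$. The moduli space of a concatenation is the fiber product over $B$ of those of the pieces, where a piece in a symplectization contributes a constant factor.

\begin{convention}\label{convention: trees}
We discard the trees of $\T^\pm$ with empty moduli space. We keep $T\in\T$ only if it has a face each of whose vertices carries a curve for some $b$, which may depend on the vertex. The remaining trees are closed under gluing and concatenation.
\end{convention}

Let $\T^L\subset\T$ consist of the trees whose positive end has action $\leq L$. It has finitely many isomorphism classes, by SFT compactness and the fact that each negative end of a nontrivial curve in a symplectization has smaller action than its positive end. The maximal trees can be listed so that every cobordism vertex of a proper face of $T$ precedes $T$.

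The fiber over $\infty$ has a finer stratification. Let $\T_\infty$ be the category of connected trees of Setup IV which lie over $\infty$ and have nonempty moduli space. Their vertices may lie in $W_1$, $\R\times M_0$, or $W_2$. Collapsing the edges labeled by orbits of $M_0$ gives a functor $\T_\infty\to\T$, $T\mapsto\bar T$, which respects concatenation. For $b<\infty$ we set $\T_b=\T$ and $\bar T=T$. A {\em face of $T\in\T$ in $\T_b$} is a tree $T'\in\T_b$ with a morphism $\bar T'\to T$. For $T\in\T$, the words ``interior'' and ``boundary'' always refer to the stratification by $\T$.

\subsection{Modules}

As in \cite[Section 4]{Pa2}, a {\em module} $X$ with {\em ends} $X^\pm$ consists of functors $X$ and $X^\pm$ from $\T$ and $\T^\pm$ to complexes over $\Q$, together with natural, associative, and symmetric maps $\bigotimes_iX(T_i)\to X(\#_iT_i)$ for all concatenations. A $\Z$-graded dga $R$ gives a constant module. If $X$ is a module, then $X\otimes\Omega$ is a module with the same ends. Fiber products of modules are formed tree by tree.

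The basic module is
$$\Q[\T](T)=\bigoplus_{T'\to T}(\mathfrak o_{T'}\otimes\Q)_{\op{Aut}(T'/T)},$$
where $\mathfrak o_{T'}$ is in degree $d(T')$. Writing $[T]$ for a generator of $\mathfrak o_T$, its differential is $\bdry[T]=\sum|\op{Aut}(T'/T)|^{-1}[T']$, summed over the codimension one faces with their boundary orientations. For a morphism $w$ out of $\Q[\T]$ we abbreviate $w([T])$ and $w(\bdry[T])$ to $w(T)$ and $w(\bdry T)$. This module is free in the following sense:
\begin{enumerate}
\item[(F)] Given morphisms $\Q[\T^\pm]\to X^\pm$, an extension $w:\Q[\T]\to X$ amounts to choosing, successively for each maximal $T$, an $\op{Aut}(T)$-equivariant chain $w(T)$ of degree $d(T)$ whose boundary is the already determined cycle $w(\bdry T)$. The analogous statements hold for $\T^\pm$ and $\T^L$.
\end{enumerate}
A {\em homotopy} is a morphism $\Q[\T]\to X\otimes\Omega$ which is constant in $r$ on the ends.

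A morphism $n:\Q[\T]\to R$ is called a {\em system of counts}. The identity $dn(T)=n(\bdry T)$ is the master equation. Hence the formulas of \cite[Section 1]{Pa2} give $R$-linear differentials on the orbit algebras of $M_\pm$ tensored with $R$, and an $R$-linear dga morphism $\Phi_n$ between them. In particular, {\em a homotopy of rational counts gives a dga homotopy.}

We define $\Q[\T_b](T)$, for $T$ in $\T_b$ or $\T$, by the same formula using faces in $\T_b$. There is a morphism of modules $\delta:\Q[\T]\to\Q[\T_b]$. It is the identity if $b<\infty$. If $b=\infty$, then $\delta[T]$ is the part of the boundary of $[T]$ in Setup IV which lies over $\infty$, i.e., the weighted sum of the $T'$ with $\bar T'=T$ and no vertex in $\R\times M_0$. Concatenating counts for $W_1$ and $W_2$ and composing with $\delta$ gives the counts of the composite dga morphism. This is the term at $\infty$ in the master equation of Setup IV.

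\subsection{Implicit atlases and gluing}

By \cite[Section 3]{Pa2}, $\M(T)$ has an implicit atlas. Its index set $\At(T)$ consists of the thickening data attached to the connected subtrees of $T$. Each $\kappa\in\At(T)$ comes with a finite group $\Gamma_\kappa$ and a representation $O_\kappa$, and we write $\Gamma_I$ and $O_I$ for their products over a finite set $I$. There are thickened moduli spaces $X(T)_I\to B$ with $X(T)_\varnothing=\M(T)$, and maps $s_\kappa:X(T)_I\to O_\kappa$ for $\kappa\in I$. For $I\subset J$ there is a map $\psi_{IJ}$ which identifies $s_{J\setminus I}^{-1}(0)/\Gamma_{J\setminus I}$ with an open subset of $X(T)_I$. The open regular locus $X(T)_I^{\op{reg}}$ is defined by surjectivity of the linearized operator {\em at fixed $b$}. The preimage under $\psi_{IJ}$ of a regular point is regular, and every point of $\M(T)$ comes from a regular point of some $X(T)_I$. We use the following properties.

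\begin{enumerate}
\item[(A1)] We have $\At(T)\subset\At(T')$ for each face $T'\to T$, and $\bigsqcup_i\At(T_i)\subset\At(\#_iT_i)$. Since a thickening datum only affects the components in its subtree, thickenings and regular loci of concatenations are fiber products over $B$.
\item[(A2)] For $T\in\T_b$, the fiber $\M(T)_b$ has a larger atlas $\At_b(T)\supset\At(\bar T)$ which also contains the Setup II thickening data of $\widehat W_b$, or the data of $W_1$, $M_0$, and $W_2$ if $b=\infty$. For $b\in\bdry B$ this is Pardon's atlas on the stratum over $b$. The other $b$ become endpoints on restricting the family and its thickening data to $[0,b]$.
\item[(A3)] \cite[Theorems 3.31 and 3.32]{Pa2} Let $x\in X(T)_J$ have type $T'$, with $s_{J\setminus I}(x)=0$ and $\psi_{IJ}(x)$ regular. Near $x$, the space $X(T)_J$ is homeomorphic to $G_{T'//T}\times O_{J\setminus I}\times\R^k$ for some $k$, where $G_{T'//T}$ is the space of gluing parameters of \cite[Section 2.5]{Pa2}. The homeomorphism commutes with the stratification, with $s_{J\setminus I}$, and with the projection to $B$. Each closed face of the model is a topological manifold whose boundary is the union of its smaller faces. The orientations given by the lines $\mathfrak o_T$ and the orientation of $B$ are compatible with boundaries and products.
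\end{enumerate}
Buildings with asymptotic markers have no automorphisms. Hence a local face of type $T'$ at a point of $X(T)_I$ is the homeomorphic image of a neighborhood of exactly $|\op{Aut}(T'/T)|$ points of $X(T')_I$.

\begin{lemma}\label{lemma: product}
In the situation of (A3), $X(T)_J$ is homeomorphic near $x$ to $B\times G\times O_{J\setminus I}$, where $G$ is the product of a Euclidean space and a Setup II space of gluing parameters. The projection to $B$, the stratification by faces in $\T$, and the map $s_{J\setminus I}$ are given by the three factors.
\end{lemma}

\begin{proof}
For $b<\infty$ the space $G_{T'//T}$ is such a product by definition. Suppose $b=\infty$. By (A1) we may assume that $T$ is maximal. Exponentiate the gluing parameters so that they lie in $[0,1)$. Those belonging to the two outer symplectizations form a Setup II parameter space, and they alone determine the face in $\T$. The others are $h=e^{-b}$, a number $h_e$ for each edge labeled by an orbit of $M_0$, and a number $h_v$ for each vertex in $\R\times M_0$. They satisfy $h_v=h_eh_{v'}$ whenever such an edge $e$ goes from $v$ down to $v'$, where $h_v:=h$ if $v$ lies in $W_1$ and $h_{v'}:=1$ if $v'$ lies in $W_2$.

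The map $(y,z)\mapsto(yz,y^2-z^2)$ is a homeomorphism $[0,\infty)^2\to[0,\infty)\times\R$. Working downward, we may therefore replace $(h_e,h_{v'})$ by $h_e^2-h_{v'}^2$ for each vertex $v'$ in $\R\times M_0$. These differences, together with $h$, are free coordinates near the origin.
\end{proof}

Thus every fiber $\M(T)_b$, including the one over $\infty$, has an oriented implicit atlas with boundary of dimension $d(T)$.

\subsection{Virtual chains}\label{subsection: virtual chains}

For finite sets $I\subset J\subset K\subset\At(T)$, let $Y=Y_{IJK}$ be the space of triples
$$(e,t,x)\in O_K\times[0,\infty)^I\times X(T)^{\op{reg}}_J$$
such that $s_\kappa(x)=t_\kappa e_\kappa$ for all $\kappa\in J$ and $\psi_{I_tJ}(x)$ is regular. Here $t_\kappa=0$ for $\kappa\notin I$, and $I_t=\{\kappa\mid t_\kappa>0\}$. The closed subset $Z=\{e=0\}$ maps to $\M(T)$.

Fix $b$. Take the relative singular chains $C_{*+\dim O_K}(Y_b,Y_b- Z)$, twist by the dual orientation line of $O_K$, and pass to $\Gamma_K$-invariants. Then take the homotopy colimit over $I\subset J$ using the maps $\psi$, and the direct limit over $K$ using cross products with fixed fundamental cycles of the $O_\kappa$. The result is the {\em virtual chain complex} $C(T;\At)$ of the atlas $\At$. Replacing $(Y_b,Y_b-Z)$ by $(O_K,O_K-\{0\})$ gives a complex with homology $\Q$ in degree $0$, which receives a map from $C(T;\At)$ by projection to $e$.

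Since the atlas varies with the face, one sets
\begin{equation}\label{eqn: V}
V_b(T)=\bigoplus_{p\geq0}\ \bigoplus_{T_0\to\dots\to T_p\to T}C(T_0;\At(T_p))[p].
\end{equation}
This is the normalized total complex of a simplicial object, where the sum is over isomorphism classes of strings and one takes coinvariants by their automorphisms. The same formula for the pairs $(O_K,O_K-\{0\})$ defines $E_b(T)$. Cross products and shuffles make $V_b$ and $E_b$ into modules, and the projections define a morphism $s:V_b\to E_b$. Their ends $V^\pm$ and $E^\pm$ are defined in the same way.

For a closed set $\Sigma\subset\M(T)$, the {\em localization} at $\Sigma$ is the quotient complex obtained by replacing $Z$ by the preimage $Z^\Sigma$ of $\Sigma$. We denote it by a superscript $\Sigma$, or $x$ if $\Sigma=\{x\}$. For a face of $T$ we localize at the preimage of $\Sigma$; the result is zero if this preimage is empty. The following properties hold for any compact space with an oriented implicit atlas with boundary \cite[Section 4]{Pa1}, \cite[Section 4]{Pa2}.

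\begin{enumerate}
\item[(V1)] $H_kC(T;\At)\cong\check H^{d(T)-k}(\M(T)_b,\bdry\M(T)_b)\otimes\mathfrak o_T$, compatibly with localization. In particular, a class of degree $d(T)$ is zero if its localizations at all interior points are zero. Enlarging the atlas induces a quasi-isomorphism, also after localizing at a point.
\item[(V2)] $C(T;\At)^x$ is acyclic if $x$ is a boundary point. If $x$ is interior, its homology has rank one and is generated by the {\em local class} in degree $d(T)$. In any regular chart containing $x$, included in $Y_{III}$ as $\{t=(1,\dots,1)\}$, the local class is $|\Gamma_I|^{-1}$ times the fundamental class of $X(T)^{\op{reg}}_{I,b}$. Local classes are preserved by enlargements and cross products.
\item[(V3)] The inclusion $C(T;\At(T))\to V_b(T)$ is a quasi-isomorphism, also after localizing at a point. (By (V1) one may replace every atlas in \eqref{eqn: V} by $\At(T)$, and appending $T$ to a string is then a contraction.)
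\end{enumerate}

If $x\in\M(T)$ is interior, then all proper faces localize to zero at $x$. Hence, for any morphism $w:\Q[\T]\to V_b$, the chain $w(T)$ localizes to a cycle, whose class only depends on the homotopy class of $w$.

\begin{defn}
The morphism $w$ is {\em fundamental} if $w(T)$ localizes to the local class for every $T$ and every interior point of $\M(T)_b$.
\end{defn}

Finally we recall the perturbation data of \cite[Theorem 1.1 and Section 4]{Pa2}. Here $V$ and $E$ are formed with the atlases of Setup I or II.
\begin{enumerate}
\item[($\Theta$)] A perturbation datum $\theta$ provides a fundamental morphism $w:\Q[\T]\to V$, a quasi-isomorphism of modules $q:P\to E$, a lift $\widetilde w:\Q[\T]\to P$ of $sw$, and a morphism $p:P\to\Q$ which induces the canonical identification $H_0(P)=H_0(E)=\Q$. The virtual counts are $p\widetilde w$. Perturbation data exist for the ends, and any such pair extends to a perturbation datum for a cobordism.
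\end{enumerate}
Pardon defines these objects on the trees with nonempty moduli space, and we extend them by zero to the trees of Convention~\ref{convention: trees}. {\em From now on, morphisms to virtual chains extend the morphisms $w^\pm$ given by $\D_\pm$.}

\section{From chains to counts}\label{section: counts}

The goal of this section is to assign a homotopy class of counts to a morphism $\Q[\T]\to E$, in a way that is natural in $E$.

\subsection{Lifting}

The following lemma also holds for $\T^L$ in place of $\T$, and part (1) holds for $\T^\pm$.

\begin{lemma}\label{lemma: lifting}
Let $f:X\to X'$ be a morphism of modules which is a quasi-isomorphism on each tree, and let $w':\Q[\T]\to X'$ be a morphism.
\begin{enumerate}
\item If $f$ is surjective, then any lift of $w'$ on the ends extends to a lift of $w'$.
\item If $f$ is surjective, then a homotopy in $X'$ lifts to a homotopy between any given lifts of its endpoints which agree on the ends.
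\item If $f$ is the identity on the ends, then $w'$ is homotopic to $fw$ for some $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use (F). If $y$ is a preimage of $w'(T)$, then $\bdry y-w(\bdry T)$ is a cycle in the acyclic complex $\ker f$. Subtract a primitive from $y$ and average over $\op{Aut}(T)$.

(2) Apply (1) to $X\otimes\Omega\to(X'\otimes\Omega)\times_{X'\times X'}(X\times X)$, which is surjective with acyclic kernel.

(3) Apply (1) to the evaluation at $r=1$ on $X\times_{X'}(X'\otimes\Omega)$, where the fiber product is taken at $r=0$.
\end{proof}

\subsection{Removing the action bound}

Fix rational counts on the ends.

\begin{lemma}\label{lemma: ML}
Homotopy is an equivalence relation on rational counts, on $\T$ and on each $\T^L$. If $n_0$ and $n_1$ are homotopic on $\T^L$ for every $L$, then they are homotopic.
\end{lemma}

\begin{proof}
By (F), counts with values in $R$ are the same as dga morphisms $\mathfrak U\to R$. Here $\mathfrak U$ is the triangular $\Z$-graded dga generated by the lines $(\mathfrak o_T\otimes\Q)_{\op{Aut}(T)}$ with $T$ maximal, and its differential is given by the master equation. This proves the first assertion.

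The dga $\mathfrak U$ is the union of the finitely generated triangular subalgebras $\mathfrak U^L$, $L=1,2,\dots$, corresponding to $\T^L$. The simplicial sets $\mathcal K^L=\op{Hom}(\mathfrak U^L,\Omega_\bullet)$ form a tower of Kan fibrations with limit $\op{Hom}(\mathfrak U,\Omega_\bullet)$. Translate the generators so that $n_0$ vanishes on them. Then $\mathfrak U^L$ is the Chevalley-Eilenberg algebra of a finite-dimensional $L_\infty$-algebra $\mathfrak g^L$, which is nilpotent by triangularity, and $\mathcal K^L$ is its Maurer-Cartan simplicial set \cite{Ge}.

For nilpotent $L_\infty$-algebras there is a natural bijection $H_0(\mathfrak g^L)\cong\pi_1(\mathcal K^L,n_0)$ \cite[Theorem 1.1]{Be}. The images of $H_0(\mathfrak g^{L'})$ in $H_0(\mathfrak g^L)$, for $L'\geq L$, are decreasing subspaces of a finite-dimensional vector space. Hence the tower of fundamental groups is Mittag-Leffler and its $\lim^1$ is trivial. The exact sequence of pointed sets
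$$*\to{\lim}^1\pi_1(\mathcal K^L,n_0)\to\pi_0(\lim\mathcal K^L)\to\lim\pi_0(\mathcal K^L)$$
of \cite[Theorem IX.3.1]{BK} shows that $n_1$ lies in the component of $n_0$.
\end{proof}

\subsection{Normalized counts}

The morphism $p$ in ($\Theta$) is a choice, and we replace it by a functorial construction. A module $E$ is {\em augmented} if it has no homology in negative degrees and comes with a morphism $H_0(E)\to\Q$. The modules $P$ and $E_b$ are augmented, as is every homotopy colimit of the complexes of the pairs $(O_K,O_K-\{0\})$ which appears below.

Let $E_{\geq0}\subset E$ consist of the chains of positive degree and the cycles of degree zero. It is a submodule, and its inclusion is a quasi-isomorphism. Set
$$E^\sharp=\{h\in E\otimes\Omega\mid h|_{r=0}\in E_{\geq0}\}.$$
Evaluation at $r=1$ is a surjective quasi-isomorphism $E^\sharp\to E$. Evaluation at $r=0$ gives a morphism
$$\pi:E^\sharp\to E_{\geq0}\to H_0(E)\to\Q.$$
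Both are natural in $E$. Note that $\Q^\sharp=\Omega$.

For each choice $\D$ of auxiliary data on a contact manifold we fix, once and for all, a lift $\widehat w$ of $\widetilde w$ to $P^\sharp$. Let $\A'(\D)$ be the dga defined by the counts $\pi\widehat w$. On the ends of a cobordism we obtain lifts $q^\sharp\widehat w^\pm$ of $sw^\pm$ to $(E^\pm)^\sharp$.

\begin{defn}
Let $E$ be an augmented module with ends $E^\pm$ and let $y:\Q[\T]\to E$ extend $sw^\pm$. Choose a lift $\widehat y$ to $E^\sharp$ which extends $q^\sharp\widehat w^\pm$. We call $\pi\widehat y$ {\em normalized counts} for $y$ and write $\nu(y)$ for their homotopy class. The same definition applies on $\T^L$.
\end{defn}

By Lemma~\ref{lemma: lifting}(1),(2) and naturality, we have:
\begin{enumerate}
\item[(N)] $\nu(y)$ is well-defined and only depends on the homotopy class of $y$. If $f:E\to E'$ preserves augmentations and is the identity on the ends, then $\nu(fy)=\nu(y)$.
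\end{enumerate}

\begin{lemma}\label{lemma: normalization}
There are dga isomorphisms $\iota_\D:\A'(\D)\to\A(\D)$ with the following property. Let $\theta$ be any perturbation datum for a cobordism with ends $\D_\pm$, let $\Phi$ be its dga morphism, and let $n$ be normalized counts for its morphism $sw$. Then $\Phi\circ\iota_{\D_+}\simeq\iota_{\D_-}\circ\Phi_n$.
\end{lemma}

\begin{proof}
For a contact manifold, $p^\sharp\widehat w$ is a system of counts with values in $\Q^\sharp=\Omega$. It equals $\pi\widehat w$ at $r=0$ and $p\widetilde w$ at $r=1$. It therefore defines a triangular extension of $\Omega$ with restrictions $\A'(\D)$ and $\A(\D)$. Let $\iota_\D$ be the isomorphism given by Lemma~\ref{lemma: transport}.

For a cobordism, extend $\widehat w^\pm$ to a lift $\widehat w$ of $\widetilde w$ to $P^\sharp$. Then $p^\sharp\widehat w$ defines an $\Omega$-linear dga morphism between the two extensions. At $r=1$ it is $\Phi$. At $r=0$ it is defined by $\pi\widehat w=\pi q^\sharp\widehat w$, which represents $\nu(sw)$. After trivializing both extensions by Lemma~\ref{lemma: transport}, it becomes the desired homotopy.
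\end{proof}

\section{Local constancy}\label{section: constancy}

A {\em datum at $b$} is a perturbation datum for $(\widehat W_b,J_b)$ extending $\D_\pm$ if $b<\infty$, and a pair of perturbation data for $W_1$ and $W_2$ extending $\D_\pm$ and $\D_0$ if $b=\infty$. Data exist at every $b$ by ($\Theta$). A datum has normalized counts $n_b$. For $b=\infty$ these are obtained by concatenating normalized counts for $W_1$ and $W_2$ and composing with $\delta$. The goal of this section is to prove:

\begin{thm}\label{thm: counts}
For a family of type (Def) or (Comp) and any data at the two endpoints of $B$, the normalized counts are homotopic.
\end{thm}

\subsection{Families of simplices}

Let $N\subset B$ be a closed interval or a point. For a space $Y$ over $B$, let $\op{Sing}^N(Y)$ be the simplicial set whose $k$-simplices are the continuous maps $\Delta^k\times N\to Y$ over $B$. The key point is that
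\begin{equation}\label{eqn: monoidal}
\op{Sing}^N(Y\times_BY')=\op{Sing}^N(Y)\times\op{Sing}^N(Y').
\end{equation}

We repeat Section~\ref{subsection: virtual chains} with $\op{Sing}^N(Y)$ and $\op{Sing}^N(Y-Z)$ in place of the singular simplices of $Y_b$ and $Y_b-Z$, and with $O_K\times B$ in place of $O_K$. Chains on the ends and the fundamental cycles of the $O_\kappa$ are viewed as constant families. All the structure maps are induced by maps over $B$ and by cross products, which exist by (A1) and \eqref{eqn: monoidal}. We thus obtain modules $s:V_N\to E_N$ with ends $V^\pm$ and $E^\pm$. There are restriction morphisms for $N'\subset N$, and $V_{\{b\}}=V_b$. Since $N$ is contractible, the complex formed from $(O_K,O_K-\{0\})\times B$ still has homology $\Q$ in degree zero. Hence $E_N$ is augmented and restriction preserves augmentations.

\begin{lemma}[Spreading lemma]\label{lemma: spreading}
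As $N$ ranges over the interval neighborhoods of $b$, the morphism $\varinjlim V_N\to V_b$ is a surjective quasi-isomorphism. The same holds after localizing at a point over $b$.
\end{lemma}

\begin{proof}
{\em Step 1.} We claim that each $Y=Y_{IJK}\to B$ is a topological submersion, i.e., is locally the projection of a product. Take $(e,t,x)\in Y$ and let $I'=I_t$. By Lemma~\ref{lemma: product}, $X(T)_J$ is $B\times G\times O_{J\setminus I'}$ near $x$. For $\kappa\in I'$, the equation $s_\kappa=t_\kappa e_\kappa$ determines $e_\kappa$ near our point. For $\kappa\in J\setminus I'$, it determines the $O_\kappa$-coordinate of $x$. The regularity condition holds at all nearby solutions, since $\psi_{I''J}(x)$ is regular for $I'\subset I''\subset J$ and regular loci are open. Hence $Y$ is locally $B\times G\times[0,\infty)^I\times O_{K\setminus I'}$.

\s
{\em Step 2.} We claim that, for any topological submersion $Y\to B$, the map $\varinjlim\op{Sing}^N(Y)\to\op{Sing}(Y_b)$ is a trivial Kan fibration. Suppose we are given $\sigma:\Delta^k\to Y_b$ and an extension of $\sigma|_{\bdry\Delta^k}$ over $\bdry\Delta^k\times N$. Subdivide $\Delta^k$ so that each simplex is mapped into a product chart, and extend over the simplices in order of dimension.

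Let $\Delta$ be one of them, with chart $U\times N$. After shrinking $N$, the map already defined on $(\Delta\times\{b\})\cup(\bdry\Delta\times N)$ lands in this chart. Extend its $U$-component to $\Delta\times N$ using a retraction onto this subset, and take the $N$-component to be the projection. We only shrink $N$ finitely many times, so the claim follows.

\s
{\em Step 3.} Step 2 applies to $Y$ and to its open subsets $Y-Z$ and $Y-Z^x$. This gives a surjective quasi-isomorphism on relative chains. The remaining operations are invariants and coinvariants of finite groups, homotopy colimits, and direct limits. Over $\Q$ they preserve surjective quasi-isomorphisms and commute with the limit over $N$.
\end{proof}

\subsection{Uniqueness in a fiber}

\begin{lemma}\label{lemma: uniqueness}
Any two fundamental morphisms $w_0,w_1:\Q[\T^L]\to V_b$ are homotopic.
\end{lemma}

\begin{proof}
We construct the homotopy $H$ using (F). Let $T$ be maximal and suppose that $H(\bdry T)$ is defined. Set $h=(1-r)w_0(T)+rw_1(T)$. Then $z=H(\bdry T)-\bdry h$ is a cycle of degree $d(T)-1$ in $V_b(T)\otimes\Omega_\bdry$, where $\Omega_\bdry$ is the kernel of the two evaluations. Integration identifies $\Omega_\bdry$ with $\Q$ in degree $-1$ up to quasi-isomorphism. Hence $z$ is exact if and only if $[\int z]\in H_{d(T)}(V_b(T))$ is zero.

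Localize at an interior point $x$. The chains $H(\bdry T)$ and $w_i(\bdry T)$ come from proper faces and become zero. So $\int z$ localizes to $\pm(w_1(T)-w_0(T))$, whose class is zero since both morphisms are fundamental. By (V1) and (V3), $[\int z]=0$. Choose an equivariant primitive $z'\in V_b(T)\otimes\Omega_\bdry$ of $z$ and set $H(T)=h+z'$.
\end{proof}

\subsection{Local models}

We need two variants of $V_b$. For $T$ in $\T_b$ or $\T$, define $V'(T)$ by \eqref{eqn: V}, using strings of faces of $T$ in $\T_b$ and the atlases $\At_b(T_p)$. Define $V''(T)$ using the same strings and the smaller atlases $\At(\bar T_p)$. Enlarging the atlases and applying the functor $T\mapsto\bar T$ give morphisms of modules
\begin{equation}\label{eqn: zigzag}
V'\longleftarrow V''\longrightarrow V_b.
\end{equation}
They are the identity on the ends and are covered by corresponding morphisms $E'\leftarrow E''\to E_b$ of augmented modules. By (V1), the left arrow is a quasi-isomorphism, also after localizing at a point. For $T\in\T_b$, properties (V2) and (V3) apply to $V'(T)$, so it makes sense to call a morphism $\Q[\T_b]\to V'$ fundamental on the trees of $\T_b$.

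Fix $T\in\T$ and $x\in\M(T)_b$. We treat two situations at once:
\begin{enumerate}
\item[(a)] $\mathcal C$ is the category of faces of $T$ in $\T$, $N$ is a small interval neighborhood of $b$, and the target is $V_N$.
\item[(b)] $\mathcal C$ is the category of faces of $T$ in $\T_b$, $N=\{b\}$, and the target is $V'$.
\end{enumerate}
We write $\Q[\mathcal C]$ for the diagram on $\mathcal C$ given by $\Q[\T]$ or $\Q[\T_b]$. A natural transformation out of it is built face by face, as in (F).

\begin{lemma}\label{lemma: model}
For $N$ and a closed neighborhood $\Sigma\subset\M(T)$ of $x$ sufficiently small, there is a natural transformation $m$ from $\Q[\mathcal C]$ to the target localized at $\Sigma$ such that:
\begin{enumerate}
\item for each face $T'$, the chain $m(T')$ localizes to the local class at every interior point of $\M(T')$ over $\Sigma$ and $N$;
\item in case (b), $m$ factors through $V''$, and if $x$ is an interior point of $\M(T)$, then the image of $m(\delta[T])$ in $V_b(T)^x$ represents the local class.
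\end{enumerate}
\end{lemma}

\begin{proof}
Choose $I\subset\At(T)$ such that $x$ comes from regular points of $X(T)_I$. Near each of these finitely many points, the part of $X(T)_I$ over $N$ is $N\times G$, by Lemma~\ref{lemma: product} in case (a) and (A3) in case (b). Here $G$ is a union of closed faces, each of which is an oriented manifold whose boundary is the union of its smaller faces.

Choose a compact neighborhood $G_0\subset G$ of the base point. By induction on dimension, choose a fundamental chain of each face along $G_0$ whose boundary, modulo chains outside $G_0$, is the signed sum of the chains of its codimension one faces. Indeed, that sum is a fundamental cycle of the boundary along $G_0$. View these chains as constant families over $N$, and take $\Sigma$ so small that its preimage over $N$ lies in the sets $N\times G_0$.

A neighborhood of each point of $X(T')_I$ over $x$ is identified with one of these faces. Add the corresponding chains, divide by $|\Gamma_I|$, and average over $\Gamma_I$. This gives a chain in the localized complex $D(T')$ of the single chart $X(T')^{\op{reg}}_I$. A local codimension one face of type $T''\to T'$ is covered $|\op{Aut}(T''/T')|$ times, which cancels the weight in $\bdry[T']$. So we have a natural transformation $\Q[\mathcal C]\to D$.

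Let $\widehat D(T')$ be the homotopy colimit of $D$ over strings of faces of $T'$. The map $\widehat D\to D$ is a surjective quasi-isomorphism, so we can lift to $\widehat D$ face by face. The inclusion of the chart maps $\widehat D$ to $V_N^\Sigma$ in case (a) and to $(V'')^\Sigma$ in case (b). This defines $m$, and (1) follows from (V2). For (2), the image of $m(\delta[T])$ at $x$ is $|\Gamma_I|^{-1}$ times the sum of the fundamental chains of the top-dimensional faces of $X(T)_{I,b}$. These are oriented as the fiber, by the definition of $\delta$, so their sum is a fundamental cycle of the fiber at the points over $x$.
\end{proof}

\begin{lemma}\label{lemma: rigidity}
Let $w$ be a natural transformation from $\Q[\mathcal C]$ to the target whose restriction to $b$ is fundamental. After shrinking $N$ and $\Sigma$, there are equivariant chains $h(T')$ in the target localized at $\Sigma$ such that
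$$w(T')-m(T')=\bdry h(T')+h(\bdry T')\qquad\text{for all }T'\in\mathcal C.$$
\end{lemma}

\begin{proof}
First localize at $x$ and, in case (a), take the limit over $N$. Let $T_x\in\mathcal C$ be the type of $x$. If $T'$ is not isomorphic to $T_x$, then every point of $\M(T')$ over $x$ is a boundary point. By Lemma~\ref{lemma: spreading}, (V2), and (V3), the complex of $T'$ is then acyclic. The proper faces of $T_x$ have zero complexes. The cycles $w(T_x)$ and $m(T_x)$ are homologous, since both represent the local class at each point over $x$.

We can now choose $h$ by induction on faces. At each step, $w(T')-m(T')-h(\bdry T')$ is a cycle, it is exact by the above, and we average a primitive over $\op{Aut}(T'/T)$.

A compact family of simplices which misses $Z^x$ also misses $Z^\Sigma$ for small $\Sigma$. So the localization at $x$ is the direct limit of the localizations at $\Sigma$. Since there are finitely many chains and equations, they are all defined and valid for some $N$ and $\Sigma$.
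\end{proof}

\subsection{Comparison with perturbation data}

\begin{prop}\label{prop: comparison}
For each datum at $b$, with normalized counts $n_b$, there is a fundamental morphism $w_b:\Q[\T]\to V_b$ such that $\nu(sw_b)=[n_b]$.
\end{prop}

\begin{proof}
By (A2), the virtual chains of the datum map to $V'$. Concatenating them if $b=\infty$, we obtain a morphism $w:\Q[\T_b]\to V'$. By (V2) it is fundamental on the trees of $\T_b$. In the same way, the lifts which define $n_b$ give a lift of $sw$ to $(E')^\sharp$. Since $\pi$ respects concatenation, $\nu(sw\delta)=[n_b]$.

By Lemma~\ref{lemma: lifting}(3) and \eqref{eqn: zigzag}, $w\delta$ is homotopic to the image of some $w'':\Q[\T]\to V''$. Let $w_b$ be the image of $w''$ in $V_b$. By (N), $\nu(sw_b)=[n_b]$.

It remains to show that $w_b$ is fundamental. Let $x\in\M(T)_b$ be interior, where $T\in\T$. Apply Lemma~\ref{lemma: rigidity} in case (b) and evaluate on $\delta[T]$. The term $h(\bdry\delta[T])=h(\delta\bdry[T])$ comes from proper faces of $T$ in $\T$, so it vanishes at $x$. Hence $w(\delta[T])$ and $m(\delta[T])$ are homologous in $V'(T)^x$. Since $V''(T)^x\to V'(T)^x$ is a quasi-isomorphism, $w''(T)$ and $m(\delta[T])$ are homologous in $V''(T)^x$. The proposition now follows from Lemma~\ref{lemma: model}(2).
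\end{proof}

\subsection{Proof of Theorem~\ref{thm: counts}}

Fix $L$. By Proposition~\ref{prop: comparison}, there is a fundamental morphism $w_b:\Q[\T^L]\to V_b$ for each $b$. By Lemma~\ref{lemma: uniqueness} and (N), the homotopy class
$$\nu^L(b):=\nu(sw_b)$$
of counts on $\T^L$ is independent of the choice of $w_b$. It is represented by the normalized counts of any datum at $b$.

\begin{prop}\label{prop: constancy}
The function $b\mapsto\nu^L(b)$ is locally constant.
\end{prop}

\begin{proof}
{\em Step 1.} By Lemmas~\ref{lemma: spreading} and \ref{lemma: lifting}(1), $w_b$ lifts to $\varinjlim V_N$. By (F) and the finiteness of $\T^L$, the lift is given by finitely many chains and equations. Hence it comes from a morphism $w_N:\Q[\T^L]\to V_N$ for some $N$. Let $w_{b'}$ be its restriction to $b'\in N$. By (N),
\begin{equation}\label{eqn: constant}
\nu(sw_{b'})=\nu(sw_N)=\nu(sw_b).
\end{equation}

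\s
{\em Step 2.} We claim that $w_{b'}$ is fundamental for $b'$ close to $b$. Let $T\in\T^L$ and let $x\in\M(T)_b$ be any point, possibly on the boundary. Apply Lemma~\ref{lemma: rigidity} in case (a) to $w_N$. We obtain neighborhoods $N_x$ of $b$ and $\Sigma_x$ of $x$ over which
$$w_N(T)-m(T)=\bdry h(T)+h(\bdry T).$$
Restrict this equation to $b'\in N_x$ and localize at an interior point $x'\in\Sigma_x$ over $b'$. The last term vanishes, so $w_{b'}(T)$ represents the local class at $x'$ by Lemma~\ref{lemma: model}(1).

Finitely many of the $\Sigma_x$ cover a neighborhood of $\M(T)_b$. Since $\M(T)$ is compact, they cover $\M(T)_{b'}$ for $b'$ close to $b$. The claim follows because there are finitely many $T$ up to isomorphism.

\s
By Step 2, the left-hand side of \eqref{eqn: constant} is $\nu^L(b')$ for $b'$ close to $b$.
\end{proof}

Since $B$ is connected, the normalized counts at its two endpoints are homotopic on $\T^L$. This holds for every $L$, so they are homotopic by Lemma~\ref{lemma: ML}. This completes the proof of Theorem~\ref{thm: counts}.\qed

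\section{Contact homology}\label{section: contact homology}

\subsection{Cobordisms and invariance}

\begin{proof}[Proof of Theorem~\ref{thm: cobordisms}]
Abbreviate $\iota_{\D_\pm}$ and $\iota_{\D_0}$ to $\iota_\pm$ and $\iota_0$.

(1) Let $\Phi^0$ and $\Phi^1$ be defined by deformation equivalent cobordisms, with arbitrary almost complex structures and perturbation data extending $\D_\pm$. The space of tame almost complex structures with given ends is contractible, so the two are joined by a family of type (Def). By Lemma~\ref{lemma: normalization} and Theorem~\ref{thm: counts},
$$\Phi^0\iota_+\simeq\iota_-\Phi_{n_0}\simeq\iota_-\Phi_{n_1}\simeq\Phi^1\iota_+.$$
Since $\iota_+$ is an isomorphism, $\Phi^0\simeq\Phi^1$.

(2) Take a family of type (Comp) which starts at $W$. Let $n^{(1)}$ and $n^{(2)}$ be normalized counts for $W_1$ and $W_2$, so that $\Phi_{n_\infty}=\Phi_{n^{(2)}}\Phi_{n^{(1)}}$. The same two results give
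$$\Phi_W\iota_+\simeq\iota_-\Phi_{n_0}\simeq\iota_-\Phi_{n^{(2)}}\Phi_{n^{(1)}}\simeq\Phi_{W_2}\iota_0\Phi_{n^{(1)}}\simeq\Phi_{W_2}\Phi_{W_1}\iota_+.$$

(3) By (1) we may use the $\R$-invariant almost complex structure. Then $\Phi_W$ is an isomorphism of dgas, as shown in the proof of \cite[Lemma 1.2]{Pa2}. Two trivial cobordisms glue to a trivial cobordism, so $\Phi_W\Phi_W\simeq\Phi_W$ by (1) and (2). Composing with $\Phi_W^{-1}$ gives $\Phi_W\simeq\op{id}$.
\end{proof}

Theorem~\ref{thm: invariance}(1) follows by applying Theorem~\ref{thm: cobordisms} to trivial cobordisms. The homotopy inverse of $\A(\D_1)\to\A(\D_2)$ is given by the trivial cobordism in the other direction.

\begin{rmk}
The homotopies come from counts indexed by homotopy classes of curves. Weighting these counts, the same proof gives parts (1) and (2) of Theorem~\ref{thm: cobordisms} with coefficients in $\Q[H_2(W;\Z)]$.
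\end{rmk}

\subsection{Fillings}

\begin{proof}[Proof of Corollary~\ref{cor: fillings}]
Let $\epsilon_i:\A(\D_i)\to\Q$, $i=1,2$, be augmentations induced by deformation equivalent fillings. Let $f:\A(\D_1)\to\A(\D_2)$ be the equivalence of Theorem~\ref{thm: invariance}(1), with homotopy inverse $g$. Attaching a trivial cobordism does not change the deformation class of a filling, so $\epsilon_2f\simeq\epsilon_1$ by Theorem~\ref{thm: cobordisms}. This proves the first assertion.

The linearized complex of an augmented dga is $\op{Lin}(\A,\epsilon)=\ker\epsilon/(\ker\epsilon)^2$. The rest of the argument is standard; compare \cite{Cha}. Let $H:\A\to\B\otimes\Omega$ be a homotopy from $H_0$ to $H_1$ with $\A$ triangular, and let $\epsilon$ be an augmentation of $\B$. Let $\mathfrak K$ be the kernel of the $\Omega$-linear extension $\A\otimes\Omega\to\Omega$ of $(\epsilon\otimes\op{id})H$. Then $\mathfrak K/\mathfrak K^2$ is a free $\Omega$-module on the generators of $\A$, with triangular differential. Filtering by generators shows that the evaluations $\mathfrak K/\mathfrak K^2\to\op{Lin}(\A,\epsilon H_i)$ are quasi-isomorphisms.

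Taking $\B=\Q$, we see that $\epsilon_1$ and $\epsilon_2f$ have isomorphic linearized homologies. In general $H$ induces a map $\mathfrak K/\mathfrak K^2\to\op{Lin}(\B,\epsilon)\otimes\Omega$, so the linearization of $H_0$ is a quasi-isomorphism if and only if that of $H_1$ is. Hence $gf$ and $fg$ linearize to quasi-isomorphisms at every augmentation. In the sequence $f,g,f$, linearized at $\epsilon_2$ and its pullbacks, both consecutive composites are therefore quasi-isomorphisms, and so are all three maps. In particular, $\epsilon_2f$ and $\epsilon_2$ have isomorphic linearized homologies.
\end{proof}

\subsection{Stabilization}

\begin{proof}[Proof of Theorem~\ref{thm: invariance}(2)]
{\em Step 1.} (Cylinders) We recall Sullivan's cylinder \cite{Su} of a triangular dga $\A=\op{Sym}(U)$. Let $\St(U)=\op{Sym}(\bar U\oplus d\bar U)$, where $\bar U$ is $U$ with its parity reversed, and let $\op{Cyl}(\A)=\A\otimes\St(U)$. Let $\sigma$ be the odd derivation with $\sigma u=\bar u$ and $\sigma\bar u=\sigma d\bar u=0$. By triangularity, $[d,\sigma]$ is locally nilpotent, and $e^{[d,\sigma]}u$ equals $u+d\bar u$ plus terms in earlier generators. Hence $\op{Cyl}(\A)$ is a triangular extension of $\A\otimes\A$, where the second copy is $e^{[d,\sigma]}\A$. As an extension of either copy it is isomorphic to $\A\otimes\St(U)$.

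For $f:\A\to\B$, let $\op{Cyl}(f)$ be the pushout of the second copy along $f$. It is an extension of $\A\otimes\B$. As an extension of $\B$ it is $\B\otimes\St(U)$, and the retraction onto $\B$ restricts to $f$ on $\A$. We claim that:
\begin{enumerate}
\item[(i)] if $f\simeq f'$, then $\op{Cyl}(f)\cong\op{Cyl}(f')$ as extensions of $\A\otimes\B$;
\item[(ii)] if $\B=\op{Sym}(U')$ is triangular and $g:\B\to\mathfrak C$, then $\op{Cyl}(f)\otimes_\B\op{Cyl}(g)\cong\op{Cyl}(gf)\otimes\St(U')$ as extensions of $\A\otimes\mathfrak C$.
\end{enumerate}
For (i), push out along the homotopy and apply Lemma~\ref{lemma: transport}. For (ii), note that $\op{Cyl}(g)=\mathfrak C\otimes\St(U')$ deformation retracts onto $\mathfrak C$ via $\bar u\mapsto r\bar u$. So the inclusion $j:\B\to\op{Cyl}(g)$ is homotopic to $g$ followed by the inclusion $i$ of $\mathfrak C$. The two sides of (ii) are $\op{Cyl}(jf)$ and $\op{Cyl}(igf)$, and (i) applies.

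\s
{\em Step 2.} (Telescopes) Write $\A_k=\A(\D_k)=\op{Sym}(U_k)$, and let $f:\A_1\to\A_2$ and $g:\A_2\to\A_1$ be homotopy inverses. Consider the infinite telescope
$$\op{Tel}(f,g)=\op{Cyl}(f)\otimes_{\A_2}\op{Cyl}(g)\otimes_{\A_1}\op{Cyl}(f)\otimes_{\A_2}\cdots.$$
Group the factors in pairs. By (i) and (ii), each pair is isomorphic to $\op{Cyl}(\A_1)\otimes\St(U_2)$ relative to its two ends. Each $\op{Cyl}(\A_1)$ is obtained from its first end by tensoring with $\St(U_1)$. Hence
$$\op{Tel}(f,g)\cong\A_1\otimes\big(\St(U_1)\otimes\St(U_2)\big)^{\otimes\infty}.$$
Since the $U_k$ have countable dimension, $\op{Tel}(f,g)\otimes\St\cong\A_1\otimes\St$. By symmetry, $\op{Tel}(g,f)\otimes\St\cong\A_2\otimes\St$. Finally,
$$\op{Tel}(f,g)=\op{Cyl}(f)\otimes_{\A_2}\op{Tel}(g,f)\cong\St(U_1)\otimes\op{Tel}(g,f),$$
and $\St(U_1)\otimes\St\cong\St$. Therefore $\A_1\otimes\St\cong\A_2\otimes\St$.
\end{proof}

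\end{document}
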